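\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[A diffusive lower bound for the mirror model]{The Lorentz mirror model in the plane:\\ a diffusive lower bound at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Lorentz mirror model, each vertex of $\Z^2$ carries a randomly oriented diagonal mirror with probability $p$, and a ray of light travels along the edges at unit speed. Its mean squared displacement is predicted to grow at least linearly in time. We prove that the largest displacement up to time $t$ has second moment at least $ct$ for every $t$ and every $p$, with an absolute constant $c>0$. The escape estimate of Kozma and Sidoravicius gives $c\sqrt t$. We also prove the linear lower bound for the displacement at time $t$, on logarithmic average over $t$. The exponent is optimal at $p=1$. Both bounds come from a dichotomy for planar Lorentz lattice gases with independent scatterers: such a gas is either localized with stretched exponential tails or at least diffusive.
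\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $\cD=\{\pm e_1,\pm e_2\}$ be the set of directions in $\Z^2$, and write $|x|$ for the $\ell^\infty$ norm of $x$. Fix a probability measure $\nu$ on the permutations of $\cD$, and place at the vertices independent \emph{scatterers} $(\xi_x)_{x\in\Z^2}$ with law $\nu$. A \emph{state} is a pair $(x,d)\in\Z^2\times\cD$, representing a ray about to leave $x$ in direction $d$. One step of the motion is the map
\[
\Phi(x,d):=\bigl(x+d,\ \xi_{x+d}(d)\bigr),
\]
which is a bijection of the set of states. Let $D_0$ be uniform on $\cD$ and independent of $\xi$, and set
\[
(X_t,D_t):=\Phi^t(0,D_0)\quad (t\in\Z),\qquad M_t:=\max_{0\le s\le t}|X_s|,\qquad M_\infty:=\sup_{t\ge0}M_t .
\]
We call this system the \emph{Lorentz lattice gas} with law $\nu$.

Our main example is the \emph{mirror model} of Ruijgrok and Cohen \cite{RC88} with density $p\in(0,1]$. Here $\xi_x$ is the identity with probability $1-p$, and is each of the two reflections $(a,b)\mapsto(b,a)$ and $(a,b)\mapsto(-b,-a)$ with probability $p/2$.

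Two questions have guided the study of this model: whether the ray is eventually trapped, and how fast its mean squared displacement grows. It is conjectured that $M_\infty<\infty$ almost surely for every $p>0$. For $p=1$ this follows from bond percolation; see \cite[Section 13.3]{Gri99}. Nevertheless, simulations and field-theoretic arguments indicate that the mean squared displacement grows linearly when $p=1$, and linearly up to logarithmic factors when $p<1$ \cite{ZKC91,CW95,NSSO13}. In this picture the growth comes from the vanishing fraction of rays that are not yet trapped. The best rigorous lower bound that we know for general $p$ follows from the theorem of Kozma and Sidoravicius \cite{KS15} that
\begin{equation}\label{eq:KS}
\p(M_\infty\ge n)\ge \frac1{2n+1},\qquad\forall n\in\N .
\end{equation}
A ray that ever reaches distance $n$ does so within $16n^2$ steps, so \eqref{eq:KS} gives $\E[M_t^2]\ge c\sqrt t$.

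Our first result is a lower bound with the predicted exponent.

\begin{theorem}\label{t:max}
There is an absolute constant $c>0$ such that the mirror model with any density $p\in(0,1]$ satisfies
\begin{equation}\label{eq:max}
\E[M_t^2]\ \ge\ \sup_{n\in\N}\, n^2\,\p(M_t\ge n)\ \ge\ ct,\qquad\forall t\in\N .
\end{equation}
\end{theorem}

A ray could in principle make long excursions while spending nearly all of its time close to its starting point. The position at time $t$ therefore requires a separate argument.

\begin{theorem}\label{t:end}
There is an absolute constant $c>0$ such that the mirror model with any density $p\in(0,1]$ satisfies
\begin{equation}\label{eq:end}
\sum_{t=1}^{T}\frac1t\cdot\frac{\E[|X_t|^2]}{t}\ \ge\ c\log T,\qquad\forall T\in\N .
\end{equation}
In particular, $\limsup_{t\to\infty}\E[|X_t|^2]/t\ge c$, so the mirror model is not subdiffusive at any density.
\end{theorem}

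At full density, the second inequality in \eqref{eq:max} is sharp up to the constant.

\begin{proposition}\label{p:full}
There is a constant $C<\infty$ such that the mirror model with $p=1$ satisfies
\[
\sup_{n\in\N}\, n^2\,\p(M_t\ge n)\le Ct\quad\text{and}\quad \E[M_t^2]\le Ct\log(2t),\qquad\forall t\in\N .
\]
\end{proposition}

The only property of mirrors needed for the two theorems is $\E[M_\infty^2]=\infty$, which is a consequence of \eqref{eq:KS}. The general statement is a gap in the possible behaviors.

\begin{theorem}\label{t:gap}
There is an absolute constant $c>0$ such that, for every law $\nu$, the Lorentz lattice gas satisfies exactly one of the following.
\begin{enumerate}
\item[(i)] There are $a,b\in(0,\infty)$, depending on $\nu$, such that $\p(M_\infty\ge n)\le a\exp(-bn^{1/4})$ for all $n\in\N$.
\item[(ii)] Both \eqref{eq:max} and \eqref{eq:end} hold.
\end{enumerate}
\end{theorem}

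\begin{remark}
The bound for $M_t$ holds at every time, but the bound for $X_t$ is an average over times. We do not prove that $\E[|X_t|^2]\ge ct$ for each individual $t$. For $p<1$ we also do not prove a matching upper bound or the predicted logarithmic corrections, and we do not decide whether all rays are trapped.
\end{remark}

\medskip
\noindent{\bf Notations.}
We write $\N=\{1,2,\dots\}$ and $B(z,r)=\{x\in\Z^2:|x-z|\le r\}$. For a state $\omega$ and $t\in\Z$, we let $x_t(\omega)$ be the position of $\Phi^t\omega$. A state is said to lie in a set of vertices if its position does. Diameters are taken in the norm $|\cdot|$, and $\|\cdot\|$ is the Euclidean norm. The letters $c$ and $C$ denote positive absolute constants whose values may change between occurrences. Three constants are fixed throughout:
\[
K:=2^{20},\qquad \delta:=\frac1{2K},\qquad A:=4\cdot97^2 .
\]
Note that $K\delta^2=\delta/2$, and that at most $An^2$ states lie in $B(0,48n)$.

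\subsection{Diffusion constant}
Our results can also be read as statements about a slowly changing medium. Suppose that after each step, independently with probability $\mu\in(0,1]$, all the scatterers and the direction of the ray are resampled. Let $Y_t$ be the resulting position. Given the resampling times, the displacements between them are independent, and they are centered by Lemma~\ref{l:stat}(i) below. The renewal-reward theorem then gives
\[
\sigma^2(\mu):=\lim_{t\to\infty}\frac{\E[\|Y_t\|^2]}{t}=\mu^2\sum_{t\ge1}(1-\mu)^{t-1}\,\E[\|X_t\|^2].
\]
The two cases of Theorem~\ref{t:gap} behave differently as $\mu\to0$.
\begin{itemize}
\item In case (i), $\sigma^2(\mu)$ is of order $\mu$. Indeed, $\E[\|X_t\|^2]$ is bounded, and it is at least $1$ for odd $t$.
\item In case (ii), which includes the mirror model at every density,
\[
\int_\epsilon^1\sigma^2(\mu)\,\frac{d\mu}{\mu}\ \ge\ c\log(1/\epsilon),\qquad\forall\epsilon\in(0,1/4],
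\]
so that $\limsup_{\mu\to0}\sigma^2(\mu)\ge c$. This follows from \eqref{eq:end}, since for $t\le1/(2\epsilon)$ we have
\[
\int_\epsilon^1\mu(1-\mu)^{t-1}\,d\mu\ \ge\ \frac1{t(t+1)}-\frac{\epsilon^2}2\ \ge\ \frac1{4t^2}.
\]
\end{itemize}

\subsection{Overview and structure}
We look at all the rays in a box at once. Since $\Phi$ is a bijection, a piece of trajectory that has not closed up consists of distinct states, and each of them is the starting point of a ray. One long trajectory thus supplies many rays, and translation invariance turns a count of these rays into a bound for the ray from the origin.

For the maximal displacement (Section~\ref{s:max}), we first show that, outside case (i), annuli of all sizes are crossed by some trajectory with probability bounded away from zero. Fix $t$ and call a crossing slow if it lasts at least $t$ steps. Small annuli have no slow crossings, while in large annuli every crossing is slow. Consider the first scale $n$ at which slow crossings become reasonably likely. Two distant slow crossings at the preceding scale are unlikely, by independence. Hence, with probability bounded below, some slow crossing contains a fast piece. This yields $t$ states, out of order $n^2$, that travel a distance of order $n$ in time of order $t$. The contribution to the second moment is $n^2\cdot t/n^2=t$, whatever the value of $n$.

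For the endpoint (Section~\ref{s:end}), we fix the scale and let the time be a low quantile of the shortest crossing time. These quantiles grow at least geometrically from one scale to the next, and at most quadratically in the scale. Consecutive quantiles are therefore comparable on average. When they are comparable, a crossing spends a fixed fraction of its time in each of two distant regions. Section~\ref{s:full} treats $p=1$ by standard percolation estimates.

\subsection{Related works}
Lattice gases with fixed random scatterers were studied by Gunn and Ortu\~no \cite{GO85} and by Ruijgrok and Cohen \cite{RC88}. Their recurrence properties were investigated by Bunimovich and Troubetzkoy \cite{BT92} and by Quas \cite{Qua99}. For the mirror model on cylinders, bounds on the localization length were obtained by Li \cite{Li20} and Ryan \cite{Rya21}. In high dimensions and at low density, Elboim, Gloria and Hern\'andez \cite{EGH25} proved diffusive behavior over long finite time ranges. Bezuidenhout and Grimmett \cite{BG99} proved a central limit theorem for a variant in which a positive density of vertices scatter the ray randomly at each visit.

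The work closest to ours is \cite{KS15}, whose parity argument we reproduce in Lemma~\ref{l:KS}. The squaring of crossing probabilities in Lemma~\ref{l:dich} is the classical finite-size criterion of percolation; see Kesten \cite{Kes82}. The recursion in Lemma~\ref{l:rec}, a square plus an error term caused by large objects, has the form used by Gou\'er\'e \cite{Gou08} for the Poisson Boolean model. Here the large objects are fast pieces of slow trajectories, and bijectivity gains a factor $1/t$ in the error term.

\section{Maximal displacement: proof of Theorem~\ref{t:max}}\label{s:max}

In this section and the next, the law $\nu$ is arbitrary unless we say otherwise.

\subsection{Stationarity and crossings}

\begin{lemma}\label{l:stat}
\leavevmode
\begin{enumerate}
\item[(i)] The sequence $(D_t)_{t\in\Z}$ is stationary. Consequently $\E[X_t]=0$, and $(X_{u+t}-X_u)_{t\in\Z}$ has the same law as $(X_t)_{t\in\Z}$ for each $u\in\Z$.
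\item[(ii)] Let $F$ be a nonnegative measurable function of a two-sided path. For each $n\in\N$,
\[
\E\Bigl[\sum_{\omega\in B(0,48n)\times\cD}F\bigl((x_t(\omega)-x_0(\omega))_{t\in\Z}\bigr)\Bigr]\le An^2\,\E\bigl[F\bigl((X_t)_{t\in\Z}\bigr)\bigr].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Define $(\theta_y\xi)_x:=\xi_{x+y}$. Each of the maps
\[
(\xi,d)\mapsto(\theta_d\xi,d),\qquad (\xi,d)\mapsto(\xi,\xi_0(d))
\]
is invertible and preserves the law of $(\xi,D_0)$. Let $\Theta$ be the first map followed by the second. Then $\Theta^t(\xi,D_0)=(\theta_{X_t}\xi,D_t)$ for all $t\in\Z$. Since $X_{t+1}-X_t=D_t$, this proves (i). By translation invariance, the four states at any given vertex together contribute $4\,\E[F((X_t)_t)]$ to the left side of (ii), and there are $(96n+1)^2$ vertices.
\end{proof}

Let $z\in\Z^2$ and $n\in\N$. A \emph{$(z,n)$-crossing} is a sequence of states $\gamma=(\omega,\Phi\omega,\dots,\Phi^\ell\omega)$ whose positions $x_0,\dots,x_\ell$ satisfy
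\[
|x_0-z|\le n,\qquad |x_i-z|<3n\quad(0\le i<\ell),\qquad |x_\ell-z|=3n .
\]
We call $\ell$ its \emph{duration}. The set of $(z,n)$-crossings is determined by the scatterers in $B(z,3n)$.

The states of a crossing are distinct. Indeed, if $\Phi^i\omega=\Phi^j\omega$ with $0\le i<j\le\ell$, then $x_\ell=x_{\ell-(j-i)}$, which is impossible. Counting the states in $B(z,3n-1)$, we obtain
\begin{equation}\label{eq:dur}
2n\le\ell\le144n^2 .
\end{equation}

For $j\in\{1,2,3,4\}$, let
\[
r_j:=(12+8j)n,\qquad Z_j(n):=\{z\in n\Z^2:|z|=r_j\}.
\]
The set $Z_j(n)$ has $8r_j/n\le352$ elements. If $j\ne j'$, $z\in Z_j(n)$ and $z'\in Z_{j'}(n)$, then $|z-z'|\ge8n$, and so
\begin{equation}\label{eq:sep}
|x-x'|\ge2n,\qquad\forall x\in B(z,3n),\ x'\in B(z',3n).
\end{equation}

\begin{lemma}\label{l:pieces}
Every $(0,16n)$-crossing contains four disjoint consecutive subsequences $\gamma^1,\dots,\gamma^4$, appearing in this order, such that $\gamma^j$ is a $(z_j,n)$-crossing for some $z_j\in Z_j(n)$.
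\end{lemma}

\begin{proof}
Let $x_0,\dots,x_\ell$ be the positions of the crossing. We have $|x_0|\le16n$ and $|x_\ell|=48n$, and the norm changes by at most one in each step. Let $i_j$ be the first index with $|x_{i_j}|=r_j$. Rounding the coordinates of $x_{i_j}$ towards zero to multiples of $n$ gives $z_j\in Z_j(n)$ with $|x_{i_j}-z_j|\le n$. Since $|x_\ell-z_j|\ge4n$, there is a first index $i_j'>i_j$ with $|x_{i_j'}-z_j|=3n$. Let $\gamma^j$ consist of the states with indices in $[i_j,i_j']$. Up to index $i_j'$ the norm is at most $r_j+3n$. For $j\le3$ this is less than $r_{j+1}$, so $i_j'<i_{j+1}$.
\end{proof}

We refer to $\gamma^1,\dots,\gamma^4$ as the \emph{pieces} of the crossing. For a set $I$ of possible durations, define
\[
\pi(n,I):=\p\bigl(\text{some $(0,n)$-crossing has duration in }I\bigr),\qquad \pi(n):=\pi(n,\N).
\]
Let $\cB(n,I)$ be the event that, for at least two values of $j$, there are $z\in Z_j(n)$ and a $(z,n)$-crossing with duration in $I$. Outside this event, every $(0,16n)$-crossing has at most one piece with duration in $I$. The boxes in \eqref{eq:sep} are disjoint, so independence and a union bound give
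\begin{equation}\label{eq:two}
\p\bigl(\cB(n,I)\bigr)\le\binom42\,352^2\,\pi(n,I)^2\le K\,\pi(n,I)^2 .
\end{equation}

Both lower bounds will be proved under the following assumption.

\begin{assumption}\label{a:cross}
For every $n\in\N$, we have $\pi(n)\ge1/K=2\delta$.
\end{assumption}

\begin{lemma}\label{l:dich}
If Assumption~\ref{a:cross} fails, then alternative {\rm(i)} of Theorem~\ref{t:gap} holds.
\end{lemma}

\begin{proof}
Lemma~\ref{l:pieces} and \eqref{eq:two} with $I=\N$ give $K\pi(16n)\le(K\pi(n))^2$. Choose $n_0\in\N$ and $\rho\in(0,1)$ with $K\pi(n_0)\le\rho$. By induction, $K\pi(16^kn_0)\le\rho^{2^k}$ for all $k\ge0$. If $M_\infty\ge3n$, then the ray from the origin begins with a $(0,n)$-crossing. Hence, when $3\cdot16^kn_0\le m<3\cdot16^{k+1}n_0$,
\[
\p(M_\infty\ge m)\le\pi(16^kn_0)\le\rho^{2^k}\le\rho^{(m/(48n_0))^{1/4}} .
\]
The values $m<3n_0$ are covered by the choice of the prefactor $a$.
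\end{proof}

\subsection{Slow crossings: a general lower bound}

The next lemma links crossings to the displacement of the ray from the origin.

\begin{lemma}\label{l:rec}
For all $n,t\in\N$,
\begin{equation}\label{eq:rec}
\pi\bigl(16n,[t,\infty)\bigr)\le K\,\pi\bigl(n,[t,\infty)\bigr)^2+\frac{An^2}{t}\,\p(M_{3t}\ge n).
\end{equation}
\end{lemma}

\begin{proof}
Call a state $\omega$ \emph{mobile} if $\diam\{x_s(\omega):-t\le s\le2t\}\ge2n$, and let $W$ be the number of mobile states in $B(0,48n)$. By the two parts of Lemma~\ref{l:stat},
\begin{equation}\label{eq:EW}
\E[W]\le An^2\,\p\bigl(\diam\{X_s:0\le s\le3t\}\ge2n\bigr)\le An^2\,\p(M_{3t}\ge n).
\end{equation}

Suppose that there is a $(0,16n)$-crossing $(\omega,\dots,\Phi^\ell\omega)$ with $\ell\ge t$, and that $\cB(n,[t,\infty))$ does not occur. Then one of its pieces has duration less than $t$. Let $u$ and $v$ be the first and last indices of this piece. We have
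\[
0<v-u<t,\qquad |x_v(\omega)-x_u(\omega)|\ge2n .
\]
Since $\ell\ge t$, there is a set $J\subset\{0,\dots,\ell\}$ of $t$ consecutive integers that contains $u$. For each $i\in J$, both $u-i$ and $v-i$ belong to $[-t,2t]$, so $\Phi^i\omega$ is mobile. These $t$ states are distinct and lie in $B(0,48n)$. Thus $W\ge t$. We have shown that
\[
\pi\bigl(16n,[t,\infty)\bigr)\le\p\bigl(\cB(n,[t,\infty))\bigr)+\p(W\ge t).
\]
The lemma follows from \eqref{eq:two}, \eqref{eq:EW} and Markov's inequality.
\end{proof}

\begin{proposition}\label{p:max}
Under Assumption~\ref{a:cross}, the bound \eqref{eq:max} holds with an absolute constant.
\end{proposition}

\begin{proof}
The first inequality in \eqref{eq:max} is Markov's inequality. For the second, fix an integer $t\ge145$ and put
\[
q_k:=\pi\bigl(16^k,[t,\infty)\bigr),\qquad k\ge0 .
\]
By \eqref{eq:dur}, we have $q_0=0$, and $q_k=\pi(16^k)\ge2\delta$ as soon as $2\cdot16^k\ge t$. There is therefore an index $k$ with $q_k\le\delta<q_{k+1}$. For $n=16^k$, Lemma~\ref{l:rec} yields
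\[
\frac{An^2}{t}\,\p(M_{3t}\ge n)\ \ge\ q_{k+1}-Kq_k^2\ \ge\ \delta-K\delta^2=\frac\delta2 .
\]
Given an integer $s\ge435$, we apply this with $t=\lfloor s/3\rfloor\ge s/4$ and get
\[
\sup_{n\in\N}\,n^2\,\p(M_s\ge n)\ge\frac{\delta}{8A}\,s .
\]
For $1\le s<435$, the supremum is at least $\p(M_s\ge1)=1\ge s/435$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:max}}

It remains to check Assumption~\ref{a:cross} for mirrors. We include the short proof of \eqref{eq:KS} for completeness.

\begin{lemma}[Kozma and Sidoravicius \cite{KS15}]\label{l:KS}
The mirror model satisfies \eqref{eq:KS} for every $p\in(0,1]$.
\end{lemma}

\begin{proof}
Place independent mirrors with the same law on the cylinder $\Z\times(\Z/(2n+1)\Z)$. The scatterer at a vertex groups the four incident edges into two pairs, and a ray arriving along one edge of a pair leaves along the other. The edges are thus partitioned into closed trails and doubly infinite trails. A closed trail contains an even number of the $2n+1$ edges between columns $0$ and $1$. At least one of these edges therefore lies on an infinite trail. By the rotation invariance of the cylinder, the ray started from $(0,e_1)$ is unbounded with probability at least $1/(2n+1)$.

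Until it leaves $B(0,n-1)$, this ray has the same law on the cylinder as in the plane. This proves \eqref{eq:KS} conditionally on $D_0=e_1$. The other three directions follow by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:max}]
By Lemma~\ref{l:KS}, the mirror model does not satisfy alternative (i) of Theorem~\ref{t:gap}. By Lemma~\ref{l:dich}, it satisfies Assumption~\ref{a:cross}. We conclude with Proposition~\ref{p:max}.
\end{proof}

\section{Endpoint displacement: proofs of Theorems~\ref{t:end} and~\ref{t:gap}}\label{s:end}

\subsection{Quantiles of the shortest crossing time}

We work under Assumption~\ref{a:cross} in this subsection. For $k\ge0$, define
\[
\tau_k:=\min\bigl\{t\in\N:\ \pi\bigl(16^k,[1,t]\bigr)\ge\delta\bigr\}.
\]
By the assumption and \eqref{eq:dur}, this number is well defined and satisfies
\begin{equation}\label{eq:tau}
2\cdot16^k\le\tau_k\le144\cdot256^k .
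\end{equation}

\begin{lemma}\label{l:quant}
For every $k\ge0$, we have $\tau_{k+1}\ge3\tau_k$ and
\begin{equation}\label{eq:quant}
\sum_{s=1}^{\tau_{k+1}}\E[|X_s|^2]\ \ge\ \frac{2\delta}{A}\,\tau_k^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $n=16^k$. Let $\mathcal G$ be the event that some $(0,16n)$-crossing has duration at most $\tau_{k+1}$ and that $\cB(n,[1,\tau_k))$ does not occur. The minimality of $\tau_k$ gives $\pi(n,[1,\tau_k))<\delta$. By \eqref{eq:two} and the definition of $\tau_{k+1}$,
\[
\p(\mathcal G)\ge\delta-K\delta^2=\delta/2 .
\]
On $\mathcal G$, fix a $(0,16n)$-crossing $(\omega,\dots,\Phi^\ell\omega)$ with $\ell\le\tau_{k+1}$. At least three of its four pieces have duration at least $\tau_k$. The pieces are disjoint and $\mathcal G$ is nonempty, so $\tau_{k+1}\ge3\tau_k$.

Let $V$ be the number of pairs $(\omega',s)$ such that $\omega'$ is a state in $B(0,48n)$, $1\le s\le\tau_{k+1}$, and $|x_s(\omega')-x_0(\omega')|\ge2n$. On $\mathcal G$, choose two pieces of duration at least $\tau_k$. Let $i$ be an index in the earlier one and $i'$ an index in the later one. By \eqref{eq:sep}, the pair $(\Phi^i\omega,\,i'-i)$ is counted by $V$. Different choices of $(i,i')$ give different pairs, because the states of a crossing are distinct. Hence $V\ge\tau_k^2$ on $\mathcal G$. Lemma~\ref{l:stat}(ii) and Markov's inequality now give
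\[
\frac\delta2\,\tau_k^2\le\E[V]\le An^2\sum_{s=1}^{\tau_{k+1}}\p(|X_s|\ge2n)\le\frac A4\sum_{s=1}^{\tau_{k+1}}\E[|X_s|^2],
\]
which is \eqref{eq:quant}.
\end{proof}

\begin{proposition}\label{p:end}
Under Assumption~\ref{a:cross}, the bound \eqref{eq:end} holds with an absolute constant.
\end{proposition}

\begin{proof}
Fix $m\in\N$. Since $\tau_{k+1}\ge3\tau_k$, for every $s\in\N$ we have
\[
\sum_{k:\ \tau_{k+1}\ge s}\tau_{k+1}^{-2}\le\frac{9}{8s^2}.
\]
Dividing \eqref{eq:quant} by $\tau_{k+1}^2$ and summing over $0\le k<m$, we obtain
\begin{equation}\label{eq:sum}
\frac98\sum_{s=1}^{\tau_m}\frac{\E[|X_s|^2]}{s^2}\ \ge\ \frac{2\delta}A\sum_{k=0}^{m-1}\Bigl(\frac{\tau_k}{\tau_{k+1}}\Bigr)^2 .
\end{equation}
By \eqref{eq:tau}, $\tau_m/\tau_0\le72\cdot256^m\le2^{15m}$. The inequality of arithmetic and geometric means then gives
\begin{equation}\label{eq:amgm}
\sum_{k=0}^{m-1}\Bigl(\frac{\tau_k}{\tau_{k+1}}\Bigr)^2\ge m\Bigl(\frac{\tau_0}{\tau_m}\Bigr)^{2/m}\ge2^{-30}m .
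\end{equation}
For $T\ge144\cdot256$, take the largest $m\in\N$ with $144\cdot256^m\le T$. Then $\tau_m\le T$ and $m\ge c\log T$, so \eqref{eq:sum} and \eqref{eq:amgm} imply \eqref{eq:end}. For smaller $T$, it is enough to keep the term $t=1$ in \eqref{eq:end}, which equals $1$.
\end{proof}

\subsection{Proofs of Theorems~\ref{t:end} and~\ref{t:gap}}

\begin{proof}[Proof of Theorem~\ref{t:end}]
The mirror model satisfies Assumption~\ref{a:cross} by Lemmas~\ref{l:dich} and~\ref{l:KS}, so Proposition~\ref{p:end} gives \eqref{eq:end}. The bound on the upper limit follows because $\sum_{t\le T}1/t\sim\log T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
If Assumption~\ref{a:cross} fails, then (i) holds by Lemma~\ref{l:dich}. Otherwise (ii) holds by Propositions~\ref{p:max} and~\ref{p:end}. The alternatives exclude each other, since (i) implies $\E[M_\infty^2]<\infty$.
\end{proof}

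\section{Full density: proof of Proposition~\ref{p:full}}\label{s:full}

In this section we consider the mirror model with $p=1$, and we use its well-known description by bond percolation \cite[Section 13.3]{Gri99}. Identify each face of $\Z^2$ with its center $(i+\frac12,j+\frac12)$, and call the face \emph{even} if $i+j$ is even. Each vertex $x$ touches two diagonally opposite even faces. Join them by a bond, and declare the bond open if the mirror at $x$ lies along it. This is bond percolation with parameter $1/2$ on a rotated square lattice.

Every edge of $\Z^2$ borders exactly one even face. When a ray turns at $x$, the even face beside it either stays the same or moves along the mirror at $x$. The even faces beside a trajectory therefore form an open walk.

Let $\mathcal C_n$ be the event that an open path joins a face of norm at most $2n+\frac12$ to a face of norm at least $3n-\frac12$. We use two standard results. By the Russo--Seymour--Welsh theorem \cite[Section 11.7]{Gri99}, there are $n_0\ge2$ and $\rho<1$ such that $\p(\mathcal C_n)\le\rho$ for all $n\ge n_0$. By the van den Berg--Kesten inequality \cite[Section 2.3]{Gri99}, the probability that there are $k$ bond-disjoint such paths is at most $\p(\mathcal C_n)^k$.

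\begin{lemma}\label{l:exits}
Let $N_n$ be the number of states that are the last state of some $(0,n)$-crossing. Then $\sup_{n\in\N}\E[N_n]<\infty$.
\end{lemma}

\begin{proof}
Since $N_n\le96n$, we may assume that $n\ge n_0$. For each of the $N_n$ states, choose a $(0,n)$-crossing that ends there, and keep the part from its last visit to $\{|x|=2n\}$ onwards. These $N_n$ segments have no state in common, because any state of a segment determines the state at which the ray next reaches $\{|x|=3n\}$. In total they therefore visit each vertex at most four times.

The even faces beside these segments form $N_n$ open walks between the two sets of faces in the definition of $\mathcal C_n$, and each bond is used at most four times. Any set of open bonds that meets all open paths between the two sets thus has at least $N_n/4$ elements. By Menger's theorem, there are at least $N_n/4$ bond-disjoint such paths. Hence $\p(N_n\ge4k)\le\rho^k$ for all $k\in\N$, which proves the lemma.
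\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:full}]
Let $\omega$ be a state in $B(0,n)$ with $\max_{0\le s\le t}|x_s(\omega)-x_0(\omega)|\ge4n$. Then $\omega$ starts a $(0,n)$-crossing of duration at most $t$. As $\Phi$ is a bijection, $\omega$ is determined by the duration and the last state of this crossing. There are thus at most $tN_n$ such states, and translation invariance gives
\[
4(2n+1)^2\,\p(M_t\ge4n)\le t\,\E[N_n].
\]
For $m\ge4$, we take $n=\lfloor m/4\rfloor$ and use Lemma~\ref{l:exits} to get $m^2\,\p(M_t\ge m)\le Ct$. The same bound is trivial for $m\le3$. Finally, since $M_t\le t$,
\[
\E[M_t^2]=\sum_{m=1}^t(2m-1)\,\p(M_t\ge m)\le Ct\log(2t).\qedhere
\]
\end{proof}

\end{document}
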